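# Tight Lower Bounds for Swap Regret and High-Dimensional Calibration

Claude

*Autonomous unpublished manuscript*

**Abstract.** The fastest known algorithms for swap regret with many actions, and for high-dimensional calibration, need a number of rounds with $1/\varepsilon$ in the exponent. We prove matching lower bounds. For swap regret with $N$ experts, we determine the logarithm of the round complexity up to a constant factor, for all $N$ and all small $\varepsilon$. We also show that the rate $m^{O(1/\varepsilon)}$ for extensive-form games and the three calibration rates of Fishelson and Mohri are optimal. For a fixed number $d$ of classes, we prove that calibration error is at least $T^{1-O(1/\sqrt d)}$. The starting point is an idea of Rubinstein and Zhao: certify regret by a Stackelberg game in which each round is a separate action of the leader.

## 1. Problems and results

Logarithms are base 2. Learners may be randomized and computationally unbounded.

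### 1.1 Definitions

**Swap regret.** In round $t\le T$, a learner chooses a distribution $\mu_t$ on a finite set $V$ and then sees rewards $r_t:V\to[0,1]$. Its swap regret is
$$\mathrm{Swap}=\max_{\pi:V\to V}\sum_{t,v}\mu_t(v)\big(r_t(\pi(v))-r_t(v)\big).$$
We consider three settings.

- *Experts.* Here $|V|=N$ and the rewards are arbitrary.
- *Tree form.* Here $V$ is the set of pure strategies of an extensive-form player with at most $m$ terminal sequences, and rewards are linear in the sequence form.
- *Bayesian.* There are $C$ equally likely types and $N$ actions. Thus $V=[N]^C$, and $r_t(v)$ is the average over types $c$ of rewards $r_t(c,v(c))\in[0,1]$. The *polytope swap regret* [MMSS] is the minimum of Swap over all sequences $(\mu_t')$, chosen in hindsight, with the same per-type marginals as $(\mu_t)$.

**Calibration.** A forecaster chooses a finitely supported distribution $\mu_t$ on a convex set $Y\subset\mathbb R^d$ and then sees $y_t\in Y$. Its error is
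$$\mathrm{Cal}=\sum_p\Big\|\sum_t\mu_t(p)(y_t-p)\Big\|.$$
The standard cases are *multi-class* (the simplex, $\ell_1$), *multi-event* ($[0,1]^d$, $\ell_\infty$) and *Euclidean* (the unit ball, $\ell_2$). Section 6 transfers our bounds to the classical protocol with sampled forecasts.

The *round complexity* $T^*$ is the least $T$ for which some learner has expected error at most $\varepsilon T$ on every sequence.

### 1.2 Previous results

**Experts.** Blum and Mansour [BM] proved $T^*=O(N\log N/\varepsilon^2)$. Dagan, Daskalakis, Fishelson and Golowich [DDFG], and independently Peng and Rubinstein [PR], proved $T^*\le(\varepsilon^{-1}\log N)^{O(1/\varepsilon)}$.

Both papers also give lower bounds. The bound in [DDFG] is $\min\{\exp(\Omega(\varepsilon^{-1/5})),\widetilde\Omega(N/\varepsilon^2)\}$ for an oblivious adversary. With an adaptive adversary and enough experts, they obtain $\exp(\Omega(\varepsilon^{-1/3}))$. These results leave open the correct power of $1/\varepsilon$. They also leave open whether the exponent of $\log N$ must grow at all.

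**Tree form.** The same algorithms give $(m/\varepsilon)^{O(1/\varepsilon)}$. The best lower bound I know is $\exp(\Omega(\min\{m^{1/14},\varepsilon^{-1/6}\}))$ [DFGSZ, ADFGSZ]. It does not allow the hindsight minimization of polytope swap regret, for which Mansour, Mohri, Schneider and Sivan [MMSS] conjectured that exponential dependence on $C$ is necessary.

**Calibration.** Fishelson and Mohri [FM], improving on [P, FGMS], proved $T^*\le d^{O(1/\varepsilon)}$ in the multi-class and multi-event cases, and $T^*\le 2^{O(1/\varepsilon)}$ in the Euclidean case. The known lower bounds are $d^{\widetilde\Omega(\log(1/\varepsilon))}$ [P] and $\exp(\varepsilon^{-c})$ for a small constant $c$ [FGMS]. In both, $d$ grows with $1/\varepsilon$.

For fixed $d$, discretization gives error $T^{1-\Omega(1/d)}$ [FV]. The best lower bound I know for fixed $d$ is the binary bound $\Omega(T^{0.54389})$ for sampled forecasts [DDFGKO], which improves [QV].

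### 1.3 New results

We say that an error can be *forced* if there is a distribution on sequences, fixed in advance, against which every learner has at least that expected error.

**Theorem 1 (swap regret).** Let $M\ge2$, $D\ge1$ and $T\le M^D$ be integers.

(a) With $N\ge M^D(16MD)^M$ experts, swap regret $T/(16D)$ can be forced.

(b) In a tree-form problem with $m=O(D^4M\log M)$, swap regret $T/(16D)$ can be forced.

(c) For $M=2$, in a Bayesian problem with $O(D^4)$ types and $O(D^7)$ actions, polytope swap regret $T/(64D)$ can be forced.

**Theorem 2 (calibration).** Let $M,D,T$ be as above. Calibration error $T/(8D)$ can be forced

(a) in the multi-class case, if $d\ge4MD^2$;

(b) in the multi-event case, if $d\ge4MD^2$;

(c) in the Euclidean case, if $M=2$ and $d\ge128D^3$.

**Corollary 3.** For all $\varepsilon$ below an absolute constant, the following hold with absolute implied constants.

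| Problem | Range | $\log T^*$ |
|---|---|---|
| Swap regret, experts | all $N\ge2$ | $\Theta\big(\min\{\log(N/\varepsilon),\ \varepsilon^{-1}\log(\varepsilon^{-1}\log N)\}\big)$ |
| Swap regret, worst-case tree form | $m\ge\varepsilon^{-5}$ | $\Theta(\varepsilon^{-1}\log m)$ |
| Multi-class or multi-event calibration | $d\ge\varepsilon^{-3}$ | $\Theta(\varepsilon^{-1}\log d)$ |
| Euclidean calibration | $d\ge\varepsilon^{-3}$ | $\Theta(\varepsilon^{-1})$ |

The upper bounds are those cited above. The matching lower bounds are our contribution.

**Theorem 4 (fixed dimension).** Let $D\ge1$ be an integer and $d\ge128D^2$. For every $T\ge2$, multi-class calibration error
$$\frac{T^{1-7/D}}{7200\,D^3}$$
can be forced. Hence the optimal exponent of $T$ is at least $1-O(1/\sqrt d)$, and tends to 1 as $d$ grows.

Two gaps remain. Theorem 4 does not match the upper exponent $1-\Omega(1/d)$. Theorem 1(c) rules out every polytope swap regret bound of the form $\mathrm{poly}(N,C)\,T^{1-\delta}$ with constant $\delta>0$. However, it confirms the conjecture of [MMSS] only with growth $2^{\Omega(C^{1/4})}$, not $2^{\Omega(C)}$.

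## 2. The method

Rubinstein and Zhao [RZ] turn a transcript with high polytope swap regret into a game. The optimizer has one action for each round, so its mixed strategies are distributions $\alpha$ over time. By a minimax argument, they find optimizer payoffs for which playing these actions in order beats the Stackelberg value. They also show that rounds with identical rewards may need different payoffs. A normal-form precursor appears in [MMSS], and an extension to polytopes appears in [ACMMSS].

We use this correspondence in the opposite direction. We write down the optimizer's payoffs first and deduce that every learner has high regret.

For a distribution $\alpha$ on $[T]$, define
$$G(\alpha,v)=\max_{v'}\sum_t\alpha_t\big(r_t(v')-r_t(v)\big)$$
for swap regret, and $G(\alpha,v)=\|\sum_t\alpha_ty_t-v\|$ for calibration. A *certificate* is a sequence of real functions $u_t$ such that
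$$\sum_t\alpha_tu_t(v)\le G(\alpha,v)\qquad\text{for all }\alpha,v.\tag{1}$$
Read $u_t(v)$ as the optimizer's payoff for action $t$. Best responses have $G=0$, so (1) makes the Stackelberg value at most zero.

**Lemma 5.** Suppose a random sequence always comes with a certificate. Suppose each $u_t$ is independent of the data before round $t$, and $\mathbb E\,u_t(v)\ge\gamma$ for all $t,v$. Then the sequence forces error $\gamma T$. In the Bayesian setting, if each $u_t$ is additive over types, it also forces polytope swap regret $\gamma T$.

*Proof.* Put $m_v=\sum_t\mu_t(v)$. When $m_v>0$, put $\alpha^v_t=\mu_t(v)/m_v$. The error equals
$$\sum_v m_vG(\alpha^v,v)\ \ge\ \sum_{t,v}\mu_t(v)u_t(v).$$
If $u_t$ is additive over types, the right side depends only on the marginals of $\mu_t$, so it also bounds the minimum over $(\mu'_t)$. Since $\mu_t$ and $u_t$ are independent, its expectation is at least $\gamma T$. ∎

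Because (1) covers every $\alpha$, it accounts for every way in which a learner might cancel its errors later. Our certificates pay the optimizer a small constant and charge it whenever the learner's decision anticipates the future.

**The tree.** Split $[M^D]$ recursively into $M$ equal intervals, called *blocks*. The root has depth 0, and single rounds have depth $D$. Let $B_k(t)$ be the depth-$k$ block containing $t$. Each non-root block $B$ receives an independent, uniformly random *label* $a(B)$, from an alphabet specified in each proof. Only the first $T$ rounds are played. We write $\alpha(B)=\sum_{t\in B}\alpha_t$.

Tree-structured hard sequences also appear in [DDFG, PR, P]. The idea of rewards that rise with depth is taken from [DDFG].

## 3. Swap regret

Put $h_k=\frac12+\frac{k}{2D}$. Each construction contains an action $o$ with constant reward $h_0=1/2$.

**Lemma 6.** Let $v$ be an action and $B$ a possibly empty set of rounds. Suppose some action $v'$ has $r_t(v')\ge r_t(v)+1/(2D)$ throughout $B$. Then
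$$G(\alpha,v)\ge\frac1{8D}-\sum_{t\notin B}\alpha_tr_t(v).$$

*Proof.* Call the last sum $e$. If $\alpha(B)\ge1/4$, switching to $v'$ gains at least $1/(8D)-e$. Otherwise $v$ earns at most $1/4+e$, and switching to $o$ gains at least $1/4-e$. ∎

### Proof of Theorem 1(a)

Labels lie in $[K]$, where $K=16MD$. For each $k\in[D]$, each block $P$ of depth $k-1$ and each word $w\in[K]^M$, create an expert $(P,w)$ of *level* $k$.

The $i$-th child of $P$ *matches* this expert if its label is $w_i$. The expert earns $h_k$ during its matching children and 0 at all other times. In particular, let $v^*(P)$ be the expert whose word lists the true labels of the children of $P$. It earns $h_k$ throughout $P$.

There are fewer than $M^D$ non-leaf blocks, so including $o$ we have at most $M^DK^M$ experts. Any remaining experts always earn 0.

Let $\lambda_t(v)=1$ if some block that matches $v$ starts in round $t$ or later. Let $\lambda_t(v)=0$ otherwise, and in particular for $o$ and the remaining experts. We claim that
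$$u_t(v)=\frac1{8D}-\lambda_t(v)$$
is a certificate. By Lemma 6, it suffices to find a valid set $B$ outside which $r_t(v)\le\lambda_t(v)$.

- If $v=o$, take $B$ to be the root and $v'=v^*(B)$.
- If $v$ has level $k<D$ and has a matching block, let $B$ be the last one and take $v'=v^*(B)$. On $B$, the two rewards are $h_k$ and $h_{k+1}$. Any round $t\notin B$ with $r_t(v)>0$ precedes $B$, so $\lambda_t(v)=1$.
- Otherwise take $B=\emptyset$. If $r_t(v)>0$, then $v$ has level $D$ and the block $\{t\}$ matches, so $\lambda_t(v)=1$.

Rewards before round $t$ depend only on labels of blocks that start before $t$. Hence $u_t$ is independent of them. Also $\mathbb E\lambda_t(v)\le M/K=1/(16D)$. Apply Lemma 5. ∎

### Proof of Theorem 1(b)

Put
$$\delta=\frac1{32D},\qquad \ell=\lceil\log(M^D/\delta)\rceil,\qquad L=32D\ell,\qquad K=192D.$$
Labels lie in $[K]^L$.

The player first chooses either $o$ or a level $k\in[D]$. After choosing a level, it observes a pair $(c,i)\in[L]\times[M]$ and guesses a symbol in $[K]$. There are $1+DLMK=O(D^4M\log M)$ terminal sequences.

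In round $t$, the coordinate $c$ is uniform, and $i$ is the position of $B_k(t)$ among its siblings. The player earns $h_k$ if it guesses $a(B_k(t))_c$, and 0 otherwise. So a level-$k$ pure strategy $v$ has reward
$$r_t(v)=h_k\,\varphi_v(B_k(t)),$$
where $\varphi_v(B)$ is the fraction of coordinates of $a(B)$ that $v$ guesses correctly. For each block $P$ of depth $k-1$, some level-$k$ strategy $v^*(P)$ guesses the labels of all its children and earns $h_k$ throughout $P$.

Say that a depth-$k$ block $B$ *matches* a level-$k$ strategy $v$ if $\varphi_v(B)\ge\delta$. This has probability at most
$$\binom L\ell K^{-\ell}\le(e/6)^\ell\le\delta/M^D.$$
Define $\lambda_t$ as in part (a). Then $\mathbb E\lambda_t(v)\le\delta$.

The three cases in part (a) now give a valid $B$ outside which $r_t(v)\le\delta+\lambda_t(v)$. Thus $u_t(v)=1/(8D)-\delta-\lambda_t(v)$ is a certificate. It is independent of earlier rewards and has mean at least $1/(16D)$. Apply Lemma 5. ∎

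### Proof of Theorem 1(c)

We compress part (a) by letting each type use a different hash of the block's name.

Take $M=2$, labels in $[K]$ with $K=128D$, and $\delta=1/(16D)$. The types are the elements of $\mathbb F_q$, for a prime $q\in[512D^4,1024D^4]$.

A non-leaf block $P$ is addressed by fewer than $D$ bits. Use them as the coefficients of a polynomial $f_P$ over $\mathbb F_q$. The polynomials of two distinct blocks of equal depth agree at no more than $D$ points.

The actions are $o$ and the triples $(k,\sigma,w)\in[D]\times\mathbb F_q\times[K]^2$, so there are $O(D^7)$ of them. For such a triple in round $t$, let $P=B_{k-1}(t)$. For type $c$, the triple earns the reward of the expert $(P,w)$ from part (a) if $f_P(c)=\sigma$, and 0 otherwise. Define $\lambda_t(k,\sigma,w)=\lambda_t((P,w))$ and $\lambda_t(o)=0$. We claim that
$$u_t(v)=\frac1{32D}-\frac1q\sum_c\lambda_t(v(c))$$
is a certificate.

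Fix $\alpha$. Let $X_c$ be the sum of $\alpha(P)\alpha(P')$ over ordered pairs of distinct non-leaf blocks of equal depth with $f_P(c)=f_{P'}(c)$. Its average over $c$ is at most $D^2/q\le\delta^2/2$. Hence at least half the types have $X_c\le\delta^2$. Call them *good*.

Let $G_c$ be the function $G$ for type $c$ alone. We show that, for each good type $c$ and each action $j$,
$$G_c(\alpha,j)\ge\frac1{16D}-\sum_t\alpha_t\lambda_t(j).\tag{2}$$
For a block $B$ of depth $k<D$, consider the triple consisting of $k+1$, $f_B(c)$ and the labels of the children of $B$. It earns $h_{k+1}$ throughout $B$, so it can serve as $v^*(B)$. Lemma 6 then gives (2) for $j=o$.

For $j=(k,\sigma,w)$, let $\mathcal P$ be the set of depth-$(k-1)$ blocks with $f_P(c)=\sigma$. The action earns nothing outside these blocks. If $\mathcal P$ is empty, use Lemma 6 with $B=\emptyset$.

Otherwise, let $P^*$ be the member of largest $\alpha$-mass, and let $\eta$ be the total mass of the others. Removing any one member leaves mass at least $\eta$. Therefore $X_c\ge\eta^2$, and so $\eta\le\delta$.

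Inside $P^*$, the action behaves as the expert $(P^*,w)$. Choose $B$ for this expert as in part (a). The $\alpha$-weighted reward outside $B$ is at most $\delta+\sum_t\alpha_t\lambda_t(j)$, so Lemma 6 gives (2).

For the other types, $G_c\ge0$. Since $G(\alpha,v)$ is the average of $G_c(\alpha,v(c))$, the claim follows.

The certificate is additive over types and independent of earlier rewards. Its mean is at least $1/(32D)-2/K=1/(64D)$. Apply Lemma 5. ∎

## 4. Calibration in high dimension

**Lemma 7.** Suppose the vectors $g_t$ have dual norm at most 1, that $\beta\ge0$, and that
$$\langle g_t,y_s\rangle\ge\beta\,\mathbf 1[s\ge t]-\eta\qquad\text{for all }s,t.$$
Then $u_t(p)=\beta/2-\eta-\langle g_t,p\rangle$ is a certificate.

*Proof.* Two independent samples $s,t$ from $\alpha$ satisfy $s\ge t$ with probability at least $1/2$. Therefore
$$G(\alpha,p)\ge\Big\langle\sum_t\alpha_tg_t,\ \sum_s\alpha_sy_s-p\Big\rangle\ge\frac\beta2-\eta-\sum_t\alpha_t\langle g_t,p\rangle.\qquad∎$$

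Let $F(t)$ consist of the leaf $\{t\}$ and all later siblings of $B_1(t),\dots,B_D(t)$. These blocks partition $[t,M^D]$. Define $E(t)$ in the same way with earlier siblings, so that it partitions $[1,t]$. Each family has at most $MD$ blocks.

### Proof of Theorem 2

**(a)** Take labels in $[d]$. Let
$$y_s=\frac1D\sum_{k=1}^De_{a(B_k(s))},$$
and let $g_t$ be the indicator vector of the set of labels of $F(t)$.

If $s\ge t$, some block of $F(t)$ contains $s$. So Lemma 7 applies with $\beta=1/D$ and $\eta=0$.

The vector $g_t$ is independent of $y_1,\dots,y_{t-1}$, and each coordinate has mean at most $MD/d\le1/(4D)$. Hence $\mathbb Eu_t(p)\ge1/(4D)$.

**(b)** Take labels in $[d]$. Let $y_s$ be the indicator vector of the set of labels of $E(s)$, and put
$$g_t=\frac12\Big(\frac1D\sum_{k=1}^De_{a(B_k(t))}-\frac1d\mathbf 1\Big).$$
Then $\|g_t\|_1\le1$. If $s\ge t$, some block of $E(s)$ contains $t$. Also $\|y_s\|_1/(2d)\le1/(8D)$. So Lemma 7 applies with $\beta=1/(2D)$ and $\eta=1/(8D)$.

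Outcomes before round $t$ depend only on blocks that *end* before $t$, so $g_t$ is independent of them. Since $\mathbb Eg_t=0$, we get $\mathbb Eu_t(p)=1/(8D)$.

**(c)** Take labels in $[K]$ with $K=128D^2$, and use coordinates $[D]\times[K]$. A depth-$k$ block $B$ owns the coordinate $(k,a(B))$. Let
$$y_s=D^{-1/2}\sum_{k=1}^De_{(k,a(B_k(s)))}.$$
Let $g_t$ be $(2D)^{-1/2}$ times the indicator of the coordinates owned by $F(t)$. Both vectors lie in the unit ball, and Lemma 7 applies with $\beta=1/(\sqrt2D)$ and $\eta=0$.

Again $g_t$ is independent of earlier outcomes. The family $F(t)$ has at most two blocks of each depth, so $\|\mathbb Eg_t\|_2\le\sqrt{2/K}=1/(8D)$. Hence
$$\mathbb Eu_t(p)\ge\frac1{2\sqrt2D}-\frac1{8D}\ge\frac1{8D}.$$

Lemma 5 completes all three cases. ∎

### Proof of Corollary 3

The upper bounds are stated in Section 1.2. We prove the lower bounds.

*Experts.* Reward one of two experts at random in round 1, and give no other rewards. This forces regret $1/2$, so $T^*\ge1/(2\varepsilon)$. That settles the case of bounded $N$.

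Now let $n=\log N$ be large, and take
$$D=\min\{\lfloor1/(32\varepsilon)\rfloor,\lfloor n/2\rfloor\},\qquad M=\big\lfloor\min\{\sqrt n,\ 2^{n/(2D)}\}\big\rfloor\ge2.$$
Both $M^D$ and $(16MD)^M$ are at most $\sqrt N$. Theorem 1(a) gives
$$\log T^*\ge D\log M=\Omega(\min\{D\log n,\ n\}).$$
If $D=\lfloor n/2\rfloor$, this is $\Omega(n)$. Otherwise $n=\Omega(1/\varepsilon)$, so $D\log n=\Omega(\varepsilon^{-1}\log(n/\varepsilon))$. Combining with $\log T^*=\Omega(\log(1/\varepsilon))$ gives the first row.

*Tree form.* Use Theorem 1(b) with $D=\lfloor1/(32\varepsilon)\rfloor$ and $M=\lfloor m^{1/6}\rfloor$. The size is $O(m^{29/30}\log m)$, which is at most $m$ for small $\varepsilon$.

*Calibration.* Use Theorem 2 with $D=\lfloor1/(16\varepsilon)\rfloor$. In parts (a) and (b), take $M=\lfloor d/(4D^2)\rfloor\ge d^{1/3}$. In part (c), note that $128D^3\le\varepsilon^{-3}$. ∎

## 5. Fixed dimension: proof of Theorem 4

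We reuse the same coordinates at geometrically decreasing amplitudes. We show first that a large bias appears at some time, and then that it cannot be erased. This division of the problem follows the pattern of [QV]. The second step uses the future-label test vectors of Theorem 2(a). All norms in this section are $\ell_1$.

### The sequence

Let $S=\lceil(\log T)/D\rceil$ and $n=2^{SD}$. Use a binary tree of depth $SD$ on $[n]$, with labels in $[K]$ for $K=64D$. Use the $128D^2$ coordinates $[D]\times\{0,1\}\times[K]$.

Consider a block $B$ of depth $(j-1)D+k$, with $j\in[S]$ and $k\in[D]$. It owns the coordinate $z(B)=(k,i,a(B))$, where $i=0$ for a left child and $i=1$ for a right child. Put
$$x_j(t)=\frac1D\sum_{k=1}^De_{z(B_{(j-1)D+k}(t))},\qquad y_t=y^\circ+\sum_{j=1}^S3^{-j}x_j(t).$$
Here $y^\circ$ is a fixed nonnegative vector of mass $1-\sum_j3^{-j}$, so $y_t$ lies in the simplex.

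Condition on the forecaster's private randomness. Only finitely many forecasts can then occur. For a fixed forecast $p$, write $\mu_t=\mu_t(p)$, with $\mu_t=0$ for $t>T$, and write $\mu(I)=\sum_{t\in I}\mu_t$. Define
$$b_t=\sum_{s\le t}\mu_s(y_s-p),\qquad Z_p=\max_t\|b_t\|.$$
The forecast $p$ contributes $\|b_n\|$ to Cal.

### Step 1: a large bias appears

Let $\gamma=3^{-S}/D$. We prove
$$\sum_p\mathbb EZ_p\ge\frac{\gamma T}{20SD}.\tag{3}$$

Consider left and right siblings $L,R$ of depth $(j-1)D+k$. Let $\phi$ be the linear functional that sums the coordinates $(k,1,\cdot)$. For $s\in L$ and $t\in R$,
$$\phi(y_t)-\phi(y_s)\ge\frac1D\Big(3^{-j}-\sum_{i>j}3^{-i}\Big)\ge\frac\gamma2.$$
So either $\phi(y_s-p)\le-\gamma/4$ throughout $L$, or $\phi(y_t-p)\ge\gamma/4$ throughout $R$. The bias changes by at most $2Z_p$ over any interval. Hence $\min\{\mu(L),\mu(R)\}\le8Z_p/\gamma$.

Descend from the root, always discarding the lighter child. We reach a leaf $t$ with
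$$\mu([n])\le8SDZ_p/\gamma+\mu_t.$$
Call a round $t$ *close* if $\|y_t-p\|<\gamma$. If $t$ is not close, then $\mu_t\le2Z_p/\gamma$. Therefore
$$\mu([n])\le10SDZ_p/\gamma+\sum_{t\text{ close}}\mu_t.$$

Fix all labels except that of the leaf $\{t\}$. This fixes $\mu_t$, while $y_t$ is uniform on $K$ points at mutual distance $2\gamma$. At most one of them makes $t$ close. So the expected close mass, summed over all $p$, is at most $T/K\le T/2$. The total mass is $T$, and (3) follows.

### Step 2: the bias persists

**Claim.** Fix $\tau\in[n]$, and condition on the labels of all blocks that start by round $\tau$. With probability at least $2^{-S}$,
$$\|b_\tau\|\le5D\,6^S\|b_n\|.$$

*Proof.* Let $I_j$ be the set of rounds of $B_{(j-1)D}(\tau)$ that come after $B_{jD}(\tau)$. In time order, $I_S,\dots,I_1$ partition $(\tau,n]$. Some of these intervals may be empty.

The interval $I_j$ is the union of the later siblings of $B_h(\tau)$ for $(j-1)D<h\le jD$. There is at most one such sibling at each depth. Let $g_j$ be the indicator of the coordinates they own, and put
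$$c_j=y^\circ+\sum_{i<j}3^{-i}x_i(\tau).$$
The construction gives two facts.

1. For $t\in I_j$, the vector $y_t-c_j$ is nonnegative, has norm at most $\frac32\,3^{-j}$, and satisfies $\langle g_j,y_t-c_j\rangle\ge3^{-j}/D$.
2. For $i<j$, the vector $c_j-c_i$ is nonnegative and has norm at most $\frac32\,3^{-i}$.

*The good events.* Let $b^{(j)}$ be the bias after the intervals $I_S,\dots,I_{j+1}$, so that $b^{(S)}=b_\tau$. Let $W_j=\mathrm{span}(b^{(j)},\,c_j-p)$.

By Auerbach's lemma, every finite-dimensional normed space has a basis of unit vectors whose coordinate functionals have norm 1. Let $f_j$ be the sum of the entrywise absolute values of such a basis of $W_j$. Then $\|f_j\|\le2$, and $|v|\le\|v\|f_j$ entrywise for all $v\in W_j$. Also define
$$w_j=\sum_{i<j}2^{i-j}3^i(c_j-c_i).$$
By fact 2, $w_j\ge0$ and $\|w_j\|\le3/2$.

Let $\mathcal G_j$ be the event
$$\langle g_j,\,6f_j+w_j\rangle\le\frac1{2D}.$$
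The vectors $f_j,w_j$ are determined before $I_j$ begins. Given all labels of blocks that start earlier, each coordinate of $g_j$ has mean at most $1/K$. By Markov's inequality, $\mathcal G_j$ fails with conditional probability at most $27D/K<1/2$. Moreover, $\mathcal G_j$ is determined by the end of $I_j$. So all $S$ events hold with probability at least $2^{-S}$. Assume that they do.

*The dominant interval.* Write $m_i=\mu(I_i)$. Choose $j$ to maximize $6^{-j}m_j$, and put $\xi=3^{-j}m_j$. Then
$$3^{-i}m_i\le2^{i-j}\xi\quad\text{for all }i,\qquad\text{and hence}\qquad\sum_im_i\le6^S\xi.\tag{4}$$

For $t\in I_i$ with $i\le j$, write
$$y_t-p=(c_j-p)+(y_t-c_i)-(c_j-c_i).$$
Summing with weights $\mu_t$ and adding $b^{(j)}$ gives $b_n=v+A-A'$, where $v\in W_j$ and
$$A=\sum_{i\le j}\sum_{t\in I_i}\mu_t(y_t-c_i),\qquad A'=\sum_{i<j}m_i(c_j-c_i).$$
Facts 1 and 2, together with (4), give
$$\|A\|\le3\xi,\qquad\langle g_j,A\rangle\ge\xi/D,\qquad0\le A'\le\xi w_j.$$

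If $\|b_n\|\le\xi$, then $\|v\|\le\xi+3\xi+\frac32\xi\le6\xi$, and so
$$\|b_n\|\ge\langle g_j,b_n\rangle\ge\frac\xi D-\xi\langle g_j,6f_j+w_j\rangle\ge\frac\xi{2D}.$$
Thus $\xi\le2D\|b_n\|$ in every case. Finally, $\|y_t-p\|\le2$, so (4) gives
$$\|b_\tau\|\le\|b_n\|+2\sum_im_i\le(1+4D\,6^S)\|b_n\|.$$
This proves the claim. ∎

### Conclusion

For $\theta>0$, apply the claim at the first time $\tau$ with $\|b_\tau\|\ge\theta$. This is valid because the event that this time equals $\tau$ is determined by the labels on which the claim conditions. We get
$$\Pr\big[5D\,6^S\|b_n\|\ge\theta\big]\ge2^{-S}\Pr[Z_p\ge\theta].$$
Integrating over $\theta$ gives $\mathbb E\|b_n\|\ge\mathbb EZ_p/(5D\,12^S)$. Summing over $p$ and using (3),
$$\mathbb E\,\mathrm{Cal}\ge\frac{T}{100\,D^3\,S\,36^S}.$$
Since $S\,36^S\le72^S\le72\,T^{7/D}$, Theorem 4 follows. ∎

## 6. Sampled forecasts and one-hot outcomes

In the classical multi-class protocol, the forecaster outputs one random $p_t$ and then sees a vertex $X_t$ of the simplex. Its error is $\sum_p\|\sum_{t:p_t=p}(X_t-p)\|$. Theorems 2(a) and 4 hold in this protocol too.

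Draw our sequence $y$, and then draw each $X_t$ independently with mean $y_t$. Round the forecasts to a finite $\zeta$-net, which increases the error by at most $\zeta T$. Define a distributional forecaster by $\mu_t(p)=\Pr[p_t=p\mid y_1,\dots,y_{t-1}]$. Then
$$\sum_t\mu_t(p)(y_t-p)=\mathbb E\Big[\sum_{t:p_t=p}(X_t-p)\ \Big|\ y\Big].$$
By Jensen's inequality, the original expected error is at least $\mathbb E\,\mathrm{Cal}-\zeta T$. Our lower bounds on $\mathbb E\,\mathrm{Cal}$ do not depend on $\zeta$, so we may let $\zeta\to0$. Taking $X_t=y_t$ gives the sampled versions of Theorem 2(b) and (c).

## References

- **[ACMMSS]** E. R. Arunachaleswaran, N. Collina, Y. Mansour, M. Mohri, J. Schneider, B. Sivan. Swap regret and correlated equilibria beyond normal-form games. EC 2025. arXiv:2502.20229.
- **[ADFGSZ]** I. Anagnostides, C. Daskalakis, G. Farina, N. Golowich, T. Sandholm, B. H. Zhang. On the complexity of correlated equilibria beyond normal-form games. arXiv:2605.17665.
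- **[BM]** A. Blum, Y. Mansour. From external to internal regret. JMLR, 2007.
- **[DDFG]** Y. Dagan, C. Daskalakis, M. Fishelson, N. Golowich. From external to swap regret 2.0. STOC 2024. arXiv:2310.19786.
- **[DDFGKO]** Y. Dagan, C. Daskalakis, M. Fishelson, N. Golowich, R. Kleinberg, P. Okoroafor. Breaking the $T^{2/3}$ barrier for sequential calibration. STOC 2025.
- **[DFGSZ]** C. Daskalakis, G. Farina, N. Golowich, T. Sandholm, B. H. Zhang. A lower bound on swap regret in extensive-form games. arXiv:2406.13116.
- **[FGMS]** M. Fishelson, N. Golowich, M. Mohri, J. Schneider. High-dimensional calibration from swap regret. NeurIPS 2025. arXiv:2505.21460.
- **[FM]** M. Fishelson, M. Mohri. High-dimensional online calibration from harmonic weights. arXiv:2610.07740.
- **[FV]** D. Foster, R. Vohra. Asymptotic calibration. Biometrika, 1998.
- **[MMSS]** Y. Mansour, M. Mohri, J. Schneider, B. Sivan. Strategizing against learners in Bayesian games. COLT 2022. arXiv:2205.08562.
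- **[P]** B. Peng. High dimensional online calibration in polynomial time. FOCS 2025. arXiv:2504.09096.
- **[PR]** B. Peng, A. Rubinstein. Fast swap regret minimization and applications to approximate correlated equilibria. STOC 2024.
- **[QV]** M. Qiao, G. Valiant. Stronger calibration lower bounds via sidestepping. STOC 2021.
- **[RZ]** A. Rubinstein, J. Zhao. Strategizing against no-regret learners in first-price auctions. arXiv:2402.08637.
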